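\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{\it Remark}
\newtheorem{example}[definition]{\it Example}
\newenvironment{pf}{\noindent{\it Proof:}}{\hfill$\Box$\par}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Classification of the simple Lie algebras with a subalgebra of finite codimension}
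\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we classify the infinite-dimensional simple Lie algebras of characteristic zero which have a proper subalgebra of finite codimension. No topology and no grading are assumed. We show that each of them is a general, special, Hamiltonian or contact algebra over a differentially simple commutative ring. This applies to every infinite-dimensional simple Lie algebra of smooth, algebraic or formal vector fields. Some examples are discussed.
\end{abstract}

\section{Introduction}

Simple Lie algebras of vector fields have been studied since the work of Lie. Cartan \cite{Ca} found four infinite-dimensional series: the algebra $W_n$ of all vector fields and the algebras $S_n$, $H_n$ and $K_n$ of those which preserve a volume form, a symplectic form or a contact structure. In the algebraic form due to Weisfeiler \cite{We} and Guillemin \cite{Gu}, his theorem concerns {\it complete} filtered Lie algebras. There are also classifications which assume a grading instead of completeness, by Kac \cite{Ka} and Mathieu \cite{Ma}.

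A simple Lie algebra of vector fields is, in general, neither complete nor graded. What it always has is a proper subalgebra of finite codimension, namely the isotropy algebra of a suitable point. If $L$ is an infinite-dimensional simple Lie algebra with such a subalgebra, over an algebraically closed field, then Cartan's theorem says that $L$ is dense in $W_n$, $S_n$, $H_n$ or $K_n$. It does not say which dense subalgebras are simple. The aim of this paper is to answer this question.

There is a natural list of candidates. One takes a commutative ring $R$ and a projective $R$-module $\Theta$ of derivations, closed under the bracket, such that $R$ has no proper non-null $\Theta$-stable ideal. One may think of a foliation all of whose leaves are Zariski dense. The four constructions of Cartan make sense for $(R,\Theta)$, provided that the volume form is replaced by a divergence operator and that the symplectic and contact forms take values in an invertible module. These algebras and their ideals were studied by Jordan \cite{Jo}, for type $W$, and by Skryabin \cite{Sk}. We will prove that there are no other examples.

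The closest earlier work is that of Razmyslov \cite{R1,R2,R3}. He discovered multilinear polynomials in the operators $\ad X$, $X\in W_n$, whose values are multiplications by functions. In this way he recovered a commutative ring from a Lie algebra of type $W$. For this type our result is essentially his. The same cannot be done for $S_n$ or $H_n$, since multiplication by a non-constant function does not preserve these algebras. For the types $S$, $H$ and $K$ we know of no earlier description of the algebra $L$ itself. Our method is to make functions act on spaces of tensors built from $L$, and then to return to $L$ by means of a differential operator. In types $S$ and $H$ this is one of the homology operators of Koszul \cite{Ko}.

Section 2 contains the definitions and the reduction to dense subalgebras. In Section 3 we prove that $L\otimes L$ has non-null elements which vanish to arbitrarily high order on the diagonal, and we study their symbols. These elements play the role of the differentiators which Billig and Futorny \cite{BF} wrote down explicitly for the vector fields on a torus. In Section 4 we show how such symbols produce a ring of functions, and we give a criterion for this ring to be differentially simple. Section 5 is devoted to the identification of $L$ in each of the four series. The classification (Theorem \ref{main}) is obtained in Section 6. Together with a theorem of Razmyslov, it also describes the finitely generated simple Lie algebras which satisfy the identities of some $W_n$. Finally, in Section 7, we discuss two examples.

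\section{Preliminaries}

All the fields in this paper have characteristic zero, and $k$ denotes the ground field. If $A$ and $B$ are $k$-subspaces, then $AB$, $A\wedge B$, $A(B),\dots$ denote the $k$-spans of the corresponding elements.

\subsection{Lie algebras of Cartan type over a ring}

\begin{definition}
A simple pair of rank $n\geq1$ consists of a commutative $k$-domain $R$ and a Lie subalgebra $\Theta\subset\Der_kR$ such that $\Theta$ is a finitely generated projective $R$-submodule of rank $n$ and the only $\Theta$-stable ideals of $R$ are $0$ and $R$.
\end{definition}

The {\it Lie algebras of Cartan type over $(R,\Theta)$} are the following subalgebras of $\Theta$ (see \cite{Sk}).

$(W)$ The algebra $\Theta$.

$(S)$ Let $n\geq3$ and let $\dv:\Theta\to R$ be a {\it divergence}, that is, a $k$-linear map with
\[
\dv(fX)=f\dv X+X(f),\qquad \dv[X,Y]=X(\dv Y)-Y(\dv X).
\]
It defines the operator $\delta:\wedge^2_R\Theta\to\Theta$ (see \cite{Hu,Ko}) given by
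\begin{equation}\label{delta}
\delta(X\wedge Y)=[X,Y]+(\dv X)Y-(\dv Y)X.
\end{equation}
We have $\dv\circ\,\delta=0$ and $\delta(fP)=f\delta(P)+P(df)$, and $\delta$ commutes with the action of divergence-free elements. The algebra of type $S$ is $\delta(\wedge^2\Theta)$.

$(H)$ Let $\Lambda$ be an invertible $R$-module with a flat $\Theta$-connection $\nabla$ and let $\omega:\wedge^2\Theta\to\Lambda$ be a closed form inducing an isomorphism $\Theta\cong\Theta^*\otimes\Lambda$. For $u\in\Lambda$, define $X_u$ by $\omega(Y,X_u)=\nabla_Yu$. Then $[X_u,X_v]=X_{\{u,v\}}$, where $\{u,v\}=\omega(X_u,X_v)$. The algebra of type $H$ is the span of the elements $[X_u,X_v]$.

$(K)$ Let $n=2m+1\geq3$ and let $\theta:\Theta\to\Lambda$ be a surjection onto an invertible module, with kernel $C$, such that $\theta([X,Y])$ induces an isomorphism $C\cong C^*\otimes\Lambda$. The algebra of type $K$ is $\{X\in\Theta\,/\,[X,C]\subset C\}$. It is mapped bijectively onto $\Lambda$ by $\theta$. We denote the inverse by $u\mapsto X_u$ and put $\{u,v\}=\theta([X_u,X_v])$.

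Let $L$ be a Lie algebra of derivations of a domain $R$. We say that $R$ is {\it $L$-simple} if its only $L$-stable ideals are $0$ and $R$. An action of $L$ on an $R$-module is always assumed to satisfy $X(fe)=X(f)e+fXe$.

\begin{lemma}\label{tors}
Suppose that $R$ is $L$-simple and that $L$ acts on a finitely generated $R$-module $G'$. Then:

$(i)$ Every $L$-stable submodule $G\subset G'$ of the same rank as $G'$ is equal to $G'$.

$(ii)$ If $G'$ is torsion-free of rank one, it is invertible.
\end{lemma}
\begin{pf}
The annihilator of $G'/G$ and, in $(ii)$, the image of the evaluation map $(G')^*\otimes G'\to R$ are non-null $L$-stable ideals. Thus, they are equal to $R$.
\end{pf}

\subsection{The completion of a simple Lie algebra}

Let $K$ be an algebraically closed field and $\cO=K[[x_1,\dots,x_n]]$. Denote by $W=W_n$ and $\Omega$ the $\cO$-modules of formal vector fields and $1$-forms, and by $V=K^n$ the fiber of $W$ at the origin. The subalgebras $S_n$ $(n\geq3)$, $H_n$ $(n=2m\geq2)$ and $K_n$ $(n=2m+1\geq3)$ consist of the fields which preserve, respectively,
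\[
dx_1\wedge\dots\wedge dx_n,\qquad \omega=\sum dp_i\wedge dq_i,\qquad C=\ker\theta,
\]
where $\theta=dt+\frac12\sum(p_i\,dq_i-q_i\,dp_i)$.

\begin{theorem}\label{cartan}{\rm\cite{Ca,Gu,We}}
An infinite-dimensional linearly compact Lie algebra over $K$, having a maximal open subalgebra which contains no non-null ideal, is topologically isomorphic to $W_n$, $S_n$, $H_n$, $K_n$, or to the extension of $S_n$ or $H_n$ by the Euler vector field.
\end{theorem}

Recall that the centroid $\Gamma$ of a simple Lie algebra $L$ is a field, and that $L\otimes_\Gamma K$ is simple for every field $K\supset\Gamma$.

\begin{lemma}\label{red}
Let $L$ be a simple Lie algebra over $k$ with centroid $\Gamma$.

$(i)$ If $L$ has a proper subalgebra of finite codimension, then $\Gamma$ is finite over $k$ and $L$ has a proper $\Gamma$-subalgebra of finite codimension.

$(ii)$ If $\dim_\Gamma L=\infty$ and $M=L\otimes_\Gamma K$ has a proper subalgebra of finite codimension, then $M$ is isomorphic to a dense subalgebra of $W_n$, $S_n$, $H_n$ or $K_n$.
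\end{lemma}
\begin{pf}
$(i)$ If $L_0$ is the given subalgebra, put $L'=\{X\in L\,/\,[X,L]\subset L_0\}$. This is a $\Gamma$-subalgebra, and it is proper because $[L,L]=L$. It contains the kernel of $L_0\to\End_k(L/L_0)$. Hence $L/L'$ is a non-null $\Gamma$-vector space of finite dimension over $k$.

$(ii)$ Take a maximal subalgebra $M_0$ of finite codimension and put $M_{j+1}=\{X\in M_j\,/\,[X,M]\subset M_j\}$. These subspaces have finite codimension and their intersection, being an ideal, is null. Theorem \ref{cartan} applies to the completion. The extensions by the Euler field are excluded because $M$ is perfect.
\end{pf}

{\it From now until the end of Section 5 we replace $k$ by the centroid. Thus, $\fs$ is one of $W_n$, $S_n$, $H_n$, $K_n$, and $L\subset\fs$ is a simple $k$-subalgebra such that $KL=L\otimes_kK$ is simple and dense in $\fs$.}

Note that $L$ generates the $\cO$-module $W$. Note also that a multidifferential operator which vanishes on arguments from $L$ vanishes on arguments from $\fs$.

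For $\fs\neq W_n$ there is a first order operator $\cO\to\fs$, $f\mapsto X_f$, whose symbol is $\xi\mapsto\pi(\xi)$ for a non-null bivector $\pi$. For $S_n$ we take $X_f=\pi(df)$ with $\pi=\partial_1\wedge\partial_2$. For $H_n$ we have $X_f=\pi(df)$, with $\pi$ the Poisson tensor. For $K_n$ we have $X_f=f\partial_t+\pi(df)$, where $\pi$ has kernel $\cO\theta$ and image $C$.

An {\it $\fs$-bundle} will be a free $\cO$-module $E$ of finite rank, with an action of $\fs$, obtained from modules of tensor fields and tensor densities by taking stable submodules and quotients. The Lie algebra $\fg_0$ of the linear parts of the fields of $\fs$ vanishing at the origin acts on the fiber $E(0)$. For $B\subset E$, we denote by $B(0)\subset E(0)$ the $K$-span of the values at the origin.

\begin{lemma}\label{fiber}
Let $B$ be an $L$-stable $k$-subspace of an $\fs$-bundle $E$. Then $B(0)$ is $\fg_0$-stable. If $B(0)\subset E'(0)$ for an $\fs$-stable direct summand $E'$ of the $\cO$-module $E$, then $B\subset E'$. In particular, $B(0)\neq0$ if $B\neq0$.
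\end{lemma}
\begin{pf}
By density, every element of $\fg_0$ is the linear part of an element of $KL$ vanishing at the origin. This gives the first assertion. If the image of $B$ in $E/E'$ is not null, take in it an element of least order of vanishing at the origin. This order is zero, since otherwise some $X\in L$ would lower it.
\end{pf}

\section{Tensors vanishing on the diagonal}

In this section $\fs\neq W_n$. We regard an element $\tau$ of $L^{\otimes p}=L\otimes_k\dots\otimes_kL$ as a power series in $p$ groups of variables $x^{(1)},\dots,x^{(p)}$ with values in $V^{\otimes p}$. This is an injective representation, because $KL=L\otimes_kK$. Let $\nu(\tau)$ be the order of vanishing of $\tau$ along the diagonal $x^{(1)}=\dots=x^{(p)}$. It is finite for $\tau\neq0$, and a partial derivative lowers it by at most one.

If $\rho\in L\otimes L$ and $\nu(\rho)\geq j$, the part of degree $j$ in $h$ of $\rho(x+h,x)$ is the {\it symbol} $P\in S^j\Omega\otimes W\otimes W$ of $\rho$. These symbols form an $L$-stable $k$-subspace $B^j$. For $X\in W$ put $\partial_X=\sum X^i\,\partial/\partial h_i$, and extend $\partial_{XY}=\partial_X\partial_Y$ to an $\cO$-linear map $M\mapsto\partial_M$ on $S^2W$. The symbol of $(\ad X\otimes1)\rho$ in degree $j-1$ is $\partial_XP$. Therefore,
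\begin{equation}\label{der}
\partial_LB^j\subset B^{j-1}.
\end{equation}
Moreover, if $j\geq1$ and $P\neq0$ then $\partial_XP\neq0$ for some $X\in L$.

\begin{proposition}\label{deep}
$B^j\neq0$ for all $j\geq0$.
\end{proposition}
\begin{pf}
From (\ref{der}), it is sufficient to prove that $\nu$ is unbounded on $L\otimes L-\{0\}$.

First, we show that $\nu$ is unbounded on $L^{\otimes p}-\{0\}$ when $p>n^2+2n$. Take linearly independent $Y_1,\dots,Y_p\in L$ and put
\[
\Delta=\sum_\sigma \mathrm{sgn}(\sigma)\,Y_{\sigma(1)}\otimes\dots\otimes Y_{\sigma(p)},\qquad
\Psi=\sum_\sigma \mathrm{sgn}(\sigma)\,\ad Y_{\sigma(1)}\otimes\dots\otimes\ad Y_{\sigma(p)}.
\]
On the diagonal, the derivatives of the components of $\Delta$ are the determinants $\det(\partial^{I_a}Y_b^{i_a})_{a,b}$. Such a determinant vanishes unless the pairs $(I_a,i_a)$ are distinct. There are only $n$ pairs with $|I|=0$ and $n^2$ pairs with $|I|=1$. Hence,
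\begin{equation}\label{count}
\nu(\Delta)\geq n^2+2(p-n-n^2)>p.
\end{equation}
The components of $\Psi\tau$ are sums of products of a derivative of order $i$ of a component of $\Delta$ and a derivative of order $p-i$ of a component of $\tau$. It follows that $\nu(\Psi\tau)\geq\nu(\tau)+1$, and so $\nu(\Psi^r\tau)\geq r$.

The operator $(f_1,\dots,f_p)\mapsto\Psi^r(X_{f_1}\otimes\dots\otimes X_{f_p})$ has principal symbol
\[
\Delta(\xi_1,\dots,\xi_p)^r\,\pi(\xi_1)\otimes\dots\otimes\pi(\xi_p)\neq0.
\]
Thus, by density, $\Psi^r\tau\neq0$ for some $\tau\in L^{\otimes p}$. This proves our first assertion.

Now, suppose that $\nu\leq c$ on $L\otimes L-\{0\}$, and let $\rho\neq0$. Applying at most $c$ operators $\ad X\otimes1$ to $\rho$, we obtain a tensor $\sum U_i\otimes U_i'$ whose restriction $M$ to the diagonal is not null. The operator
\[
(f,g)\mapsto\sum\big[[X_f,U_i],[X_g,U_i']\big]
\]
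has principal symbol $M(\xi,\eta)\,\pi(\xi,\eta)\,\pi(\xi+\eta)\neq0$. Hence $\sum[[X,U_i],[Y,U_i']]\neq0$ for some $X,Y\in L$. We have found a bidifferential operator $b:L\otimes L\to L$, of total order at most $c+3$, with $b(\rho)\neq0$.

Given $p\geq3$ and $0\neq\tau\in L^{\otimes p}$, write $\tau=\sum\rho_i\otimes\tau_i$ with the $\tau_i\in L^{\otimes(p-2)}$ linearly independent and $\rho_1\neq0$. Choose $b$ as above for $\rho_1$. Then $\tau'=\sum b(\rho_i)\otimes\tau_i$ is a non-null element of $L^{\otimes(p-1)}$ and $\nu(\tau')\geq\nu(\tau)-c-3$. By induction, $\nu$ is bounded on $L^{\otimes p}-\{0\}$ for every $p$, which is a contradiction.
\end{pf}

Next, we describe the symbols in the divergence-free case.

\begin{lemma}\label{Ssym}
Let $\fs=S_n$. If $\xi\in V^*$, $\xi\neq0$, and $a,b\in\ker\xi$, then $\xi^j\,a\otimes b\in B^j(0)$ for all $j$.
\end{lemma}
\begin{pf}
Put
\[
U_\xi=\Big\{M\in V\otimes V\,\Big/\,e^{\xi(h)}M\in\prod_jB^j(0)\Big\}.
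\]
Symbols are divergence-free in each index, so $U_\xi\subset\ker\xi\otimes\ker\xi$.

From (\ref{der}) and Proposition \ref{deep}, the space $\bigoplus B^j(0)$ is infinite-dimensional and stable under the derivations $\partial/\partial h_i$. Its graded dual is therefore an infinite-dimensional quotient of the free module $K[\partial/\partial h]\otimes(V\otimes V)^*$. The fiber of this quotient at $\xi\in V^*$ is dual to $U_\xi$, and its support is not reduced to the origin. Since each $B^j(0)$ is $SL(V)$-stable, we deduce that $U_\xi\neq0$ for all $\xi\neq0$. Moreover, $U_\xi$ is stable under the stabilizer of $\xi$. Consequently, it is $S^2\ker\xi$, $\wedge^2\ker\xi$ or their sum, the same alternative holding for all $\xi\neq0$.

Let $\lambda,\lambda'$ be multilinear Lie monomials in $q$ variables. Given $\rho_1,\dots,\rho_q\in L\otimes L$, we obtain an element of $L\otimes L$ by applying $\lambda$ to the first factors and $\lambda'$ to the second ones. This operation has constant coefficients and each of its terms contains exactly $2q-2$ derivatives. Hence, the same operation, applied to tensors which depend only on $h=x^{(1)}-x^{(2)}$, preserves $\prod B^j(0)$. We use this to exclude the first two alternatives.

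$(i)$ Suppose that $U_\xi=\wedge^2\ker\xi$. Take $\lambda=\lambda'=[\;,\;]$ and the tensors
\[
e^{h_1}(\partial_2\otimes\partial_3-\partial_3\otimes\partial_2),\qquad e^{h_2}(\partial_1\otimes\partial_3-\partial_3\otimes\partial_1).
\]
The result is $-2e^{h_1+h_2}\,\partial_3\otimes\partial_3$, whose coefficient is not skew-symmetric.

$(ii)$ Suppose that $U_\xi=S^2\ker\xi$. Take $\lambda=[[Y_1,Y_2],Y_3]$, $\lambda'=[[Y_2,Y_3],Y_1]$ and the tensors
\[
e^{h_1}\partial_2\otimes\partial_2,\qquad e^{h_2}\partial_3\otimes\partial_3,\qquad e^{h_3}\partial_1\otimes\partial_1.
\]
The result is $e^{h_1+h_2+h_3}(\partial_1-\partial_3)\otimes(\partial_2-\partial_1)$, whose coefficient is not symmetric.
\end{pf}

In the two remaining cases we work with Hamiltonian functions. Put
\[
\cL=\omega(L,L)\quad\mbox{if }\fs=H_n,\qquad\qquad \cL=\theta(L)\quad\mbox{if }\fs=K_n.
\]
Since $L$ is perfect, $\cL\subset\cO$ satisfies $\{\cL,\cL\}=\cL$ and $u\mapsto X_u$ maps $\cL$ onto $L$. The elements of $\cL\otimes\cL$ define functions of $(x^{(1)},x^{(2)})$. We denote by $A^j\subset S^j\Omega$ the space of the symbols of those which vanish to order at least $j$ on the diagonal. It is $L$-stable, the action being twisted by a density in the contact case. As before, $\partial_LA^j\subset A^{j-1}$.

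\begin{lemma}\label{Hsym}
If $\fs=H_n$ or $K_n$, then $A^j\neq0$ for all $j$.
\end{lemma}
\begin{pf}
Let $\rho=\sum U_i\otimes U_i'$ have a non-null symbol $P\in B^j$. If $\fs=H_n$, then $\sum U_i(u)\otimes U_i'(v)$ has symbol $P(du,dv)$, which is not null for suitable $u,v\in\cL$. If $\fs=K_n$, then $\sum\theta(U_i)\otimes\theta(U_i')$ is a non-null function of order at least $j$, and we differentiate its symbol down to degree $j$.
\end{pf}

\section{A ring of functions associated with a simple Lie algebra}

If $N$ is an $L$-stable $k$-subspace of an $\fs$-bundle $E$, we consider
\[
\cE(N)=\{T\in\End_\cO E\,/\,TN\subset N\},\qquad R(N)=\{f\in\cO\,/\,fN\subset N\}.
\]
They are $L$-stable $k$-algebras with unit. An element of $\cO$ is called constant if it belongs to $K$.

We will use the following fact (see \cite{Ro}, Section 1.4). For each $r$ there is a multilinear polynomial $c(y_1,\dots,y_{r^2};w_1,\dots,w_s)$ with integer coefficients, skew-symmetric in the $y_i$, whose values on $r\times r$ matrices over a commutative ring are scalar, and which is not identically null on matrices over $K$.

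\begin{lemma}\label{scal}
Suppose that $\cE(N)(0)=\End E(0)$ and that $\fg_0$ does not act on $E(0)$ by scalars. Then $R(N)$ contains a non-constant function.
\end{lemma}
\begin{pf}
Let $r$ be the rank of $E$. Choose $y_i,w_j\in\cE(N)$ such that $c_0=c(y;w)$ does not vanish at the origin. Then $c_0\in R(N)$ and the $y_i$ are a basis of $\End_\cO E$. If $T=\sum a_iy_i\in\cE(N)$, replacing $y_i$ by $T$ in $c$ gives $c_0a_i\in R(N)$.

Thus, if $R(N)\subset K$, the space $K\cE(N)$ is finite-dimensional. The infinite-dimensional simple algebra $KL$ must act trivially on it. Then $\fg_0$ commutes with $\End E(0)$, against the hypothesis.
\end{pf}

In the rest of this section, $R\subset\cO$ is an $L$-stable $k$-subalgebra with unit which contains a non-constant function, $F$ is its field of fractions and $\Theta=RL$.

\begin{lemma}\label{rank}
There are $f_1,\dots,f_n\in R$ and $Y_1,\dots,Y_n\in L$ such that $g=\det(Y_i(f_j))\in R$ is a unit of $\cO$. Consequently, $KR$ is dense in $\cO$, the $Y_i$ are a basis of $FL$ over $F$, and $\Theta\subset\bigoplus Rg^{-1}Y_i$.
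\end{lemma}
\begin{pf}
By Lemma \ref{fiber}, $(dR)(0)$ is a non-null $\fg_0$-stable subspace of $V^*$. If it were proper, we would have $\fs=K_n$ and $dR\subset\cO\theta$. This is impossible, since $df=a\theta$ implies $a\,\theta\wedge d\theta=0$. So the $f_j$ and the $Y_i$ exist, and the $f_j-f_j(0)$ are formal coordinates. By Cramer's rule, there are $g_{ij}\in R$ such that
\begin{equation}\label{cramer}
gY=\sum g_{ij}\,Y(f_j)\,Y_i,\qquad\mbox{for all }Y\in W.
\end{equation}
This gives the remaining assertions.
\end{pf}

The following is a form of a lemma of Levi \cite{Le} on differential ideals. We give a proof, because our derivations need not commute.

\begin{lemma}\label{levi}
Let $0\neq g\in R$ and let $J$ be the smallest $L$-stable ideal containing $g$. If $g\in J^2$ then $J=R$.
\end{lemma}
\begin{pf}
Write $g=\sum a_i\,w_i(g)\,w_i'(g)$, where $a_i\in R$ and $w_i,w_i'$ are words in a finite subset $\Sigma$ of $L$, with $|w_i|+|w_i'|\leq d$. If $J\neq R$, there is a valuation $v$ of $F$ which is non-negative on $R$ and positive on $J$. We embed its value group in a divisible ordered group.

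Let $\gamma_j>0$ be the minimum of $v(w(g))$ over the words $w$ in $\Sigma$ of length at most $j$. By the Leibniz rule, for every $j$ there are $a,b$ such that
\[
a+b\leq j+d,\qquad \gamma_j\geq\gamma_a+\gamma_b.
\]
Put $s=\gamma_d/(d+1)$ and $\mu_j=\gamma_j+js$. Considering separately $j\leq d$ and $j>d$, we see that $\mu_j\geq(d+1)s$. Since $\mu_j>\mu_d$ for $j>2d$, the $\mu_j$ have a minimum $\mu$. For an index $j$ at which it is attained,
\[
\mu\geq\gamma_a+\gamma_b+(a+b-d)s\geq2\mu-ds.
\]
Hence $\mu\leq ds$, a contradiction.
\end{pf}

\begin{proposition}\label{pair}
Let $G\neq0$ be a $k$-subspace of a finitely generated torsion-free $R$-module. Suppose that $G\subset JG$ for every non-null $L$-stable ideal $J$ of $R$. Then $R$ is $L$-simple, $(R,\Theta)$ is a simple pair of rank $n$ and $\Theta\otimes_R\cO=W$. Moreover, there are $g_a,f_a\in R$ and $Y_a\in L$ such that
\begin{equation}\label{dual}
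Y=\sum_a g_a\,Y(f_a)\,Y_a,\qquad\mbox{for all }Y\in W.
\end{equation}
\end{proposition}
\begin{pf}
There is an $R$-linear form $\varphi$ on the given module, with values in $R$, which does not vanish on $G$. A non-null element of $\varphi(G)$ lies in every non-null $L$-stable ideal. By Lemma \ref{levi}, the $L$-stable ideal which it generates is $R$. Thus, $R$ is $L$-simple.

The elements $g\in R$ such that $g\,\mathrm{id}_W$ is a sum of tensors $g_a\,df_a\otimes Y_a$, with $g_a,f_a\in R$ and $Y_a\in L$, form an $L$-stable ideal. It is not null by (\ref{cramer}). This proves (\ref{dual}), which exhibits a finite dual basis of $\Theta$. Hence $\Theta$ is projective. By Lemma \ref{rank}, it has rank $n$ and acts faithfully on $R$. Finally, $\Theta\otimes_R\cO\to W$ is a surjection between projective modules of the same rank.
\end{pf}

\section{The four series}

Our purpose is to prove the following result.

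\begin{theorem}\label{four}
There is a subalgebra $R\subset\cO$ such that $(R,RL)$ is a simple pair of rank $n$ and $L$ is a Lie algebra of Cartan type over it, of the same type as $\fs$.
\end{theorem}

\subsection{The general series}

Here we follow Razmyslov \cite{R2,R3}. We use Theorem 12.1 of \cite{R3}, in the following case. If $\fp$ is a simple Lie algebra of dimension $p$ over $K$, there are $q\geq1$ and a multilinear associative polynomial $\phi$ in $qp$ variables, skew-symmetric in each of $q$ sets of $p$ variables, which does not vanish identically on $\ad\fp$.

Let $\fp\cong\mathfrak{sl}_{n+1}$ be the algebra of the projective vector fields, so that $p=n^2+2n$. The values of such a polynomial on $\ad\fp$ commute with $\ad\fp$, and so they are scalars. Since $\fp$ is defined over $\mathbb Q$, we may take $\phi$ with rational coefficients.

For $Y_1,\dots,Y_{qp}\in W$ put $\Phi=\phi(\ad Y_1,\dots,\ad Y_{qp})$. Each term of $\Phi(X)$ contains exactly $qp$ derivatives. By the count which gave (\ref{count}), each skew-symmetric set absorbs at least $p$ of them. Hence $X$ is not differentiated, that is, $\Phi$ is $\cO$-linear. For suitable $Y_i\in\fp$ it is a non-null scalar, because $\fp$ generates $W$ over $\cO$.

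Thus $\mathrm{tr}\,\Phi$ is a non-null multidifferential operator in the $Y_i$. So is $\partial_1\,\mathrm{tr}\,\Phi$, as one sees from its principal symbol. By density, $\cE(L)\subset\End_\cO W$ contains an element with non-constant trace.

Now, $\cE(L)(0)$ is $\mathfrak{gl}(V)$-stable and contains the identity. If it consists of scalars, then $\cE(L)=R(L)$ by Lemma \ref{fiber}. Otherwise, it is $\End V$ with $n\geq2$, and Lemma \ref{scal} applies. In both cases $R=R(L)$ contains a non-constant function.

For a non-null $L$-stable ideal $J\subset R$, the space $JL$ is a non-null ideal of $L$, so $JL=L$. From Lemma \ref{rank} and Proposition \ref{pair}, with $G=L$, we conclude that $(R,L)$ is a simple pair.

\subsection{The special series}

Let $N=LL\subset S^2W$. From (\ref{der}), $\partial_NB^2$ is contained in $B^0$, which is the span of the tensor fields $X\otimes Y$ with $X,Y\in L$. Hence, for $P\in B^2$, the map which sends $M$ to the symmetric part of $\partial_MP$ belongs to $\cE(N)$. By Lemma \ref{Ssym}, $\cE(N)(0)$ contains the operators
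\begin{equation}\label{ones}
e_{\xi,a}:M\mapsto M(\xi,\xi)\,a^2
\end{equation}
with $\xi(a)=0$. Since
\begin{equation}\label{prod}
e_{\xi,a}\,e_{\xi',a'}=\xi(a')^2\,e_{\xi',a},
\end{equation}
it contains $e_{\xi',a}$ for a Zariski dense set of pairs $(\xi',a)$. These operators span $\End S^2V$. By Lemma \ref{scal}, $R=R(N)$ contains a non-constant function.

Let $G_0\subset L\wedge L\subset\wedge^2W$ be the space of the skew-symmetric parts of the elements of $\partial_NB^2$. It is an $L$-stable $R$-module, since $N$ is, and it is not null by Lemma \ref{Ssym}. Note that $\delta(L\wedge L)=[L,L]=L$, from (\ref{delta}).

If $J$ is a non-null $L$-stable ideal of $R$, then $\delta(JG_0)$ is an ideal of $L$. It is not null, because $\delta(fP)-f\delta(P)=P(df)$ and $dR$ generates $\Omega$. Therefore,
\[
L=\delta(JG_0)\subset\delta(J\,L\wedge L)\subset JL.
\]
By Proposition \ref{pair}, $R$ is $L$-simple and $(R,\Theta)$ is a simple pair, with $\Theta=RL$. The usual divergence maps $\Theta$ into $R$, since $\dv(fX)=X(f)$ for $X\in L$.

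Finally, $\wedge^2V$ is irreducible under $\mathfrak{sl}(V)$. So $G_0(0)=\wedge^2V$, and $G_0$ has the same rank as $\wedge^2\Theta$. From Lemma \ref{tors}, we deduce that $G_0=\wedge^2\Theta$. Hence $L=\delta(\wedge^2\Theta)$.

\subsection{The Hamiltonian series}

We begin with a lemma which also covers the contact case. For $\fs=H_n$ put $C=W$. In both cases put
\[
N=LL\cap S^2C\subset S^2W.
\]
If $\rho=\sum u_i\otimes v_i\in\cL\otimes\cL$ vanishes to order two and has symbol $P$, then
\begin{equation}\label{rel}
\sum u_iv_i=0,\qquad\sum v_i\,du_i=\sum u_i\,dv_i=0,\qquad\sum du_i\otimes dv_i=-\Hess P,
\end{equation}
the Hessian being taken with respect to $h$. It follows that
\begin{equation}\label{hess}
-(\pi\otimes\pi)\Hess P=\sum X_{u_i}\otimes X_{v_i}\in N.
\end{equation}

\begin{lemma}\label{HK}
Let $\fs=H_n$ or $K_n$. If $A^4(0)$ contains all the quartic forms in the $dp_i,dq_i$, then $R(N)$ contains a non-constant function.
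\end{lemma}
\begin{pf}
For $P\in A^4$, the endomorphism $M\mapsto(\pi\otimes\pi)\Hess(\partial_MP)$ of $S^2C$ preserves $N$, by (\ref{hess}). The form $\xi^4$ gives a non-null multiple of $e_{\xi,\pi(\xi)}$ in $\cE(N)(0)$ (see (\ref{ones})). From (\ref{prod}), we obtain $e_{\xi',\pi(\xi)}$ whenever $\pi(\xi,\xi')\neq0$. These operators span $\End S^2C(0)$, and we apply Lemma \ref{scal}.
\end{pf}

Now let $\fs=H_n$. The modules $S^jV^*$ are irreducible under $\mathfrak{sp}(V)$, so $A^j(0)=S^jV^*$ by Lemma \ref{Hsym}. Thus, $R=R(N)$ contains a non-constant function, and
\[
G_0=\partial_NA^3\subset A^1\subset\cL\,d\cL
\]
is an $L$-stable $R$-module with $G_0(0)=V^*$.

Consider the operator $\beta:\Omega\to\cO$, $\beta(\alpha)=-\langle\pi,d\alpha\rangle$ (see \cite{Ko}). It commutes with $L$ and satisfies $\beta(v\,du)=\{u,v\}$. In particular, $\beta(G_0)\subset\cL$.

Let $J$ be a non-null $L$-stable ideal of $R$. The fields $X_w$, with $w\in\beta(JG_0)$, form an ideal of $L$. For $0\neq\alpha\in JG_0$, the operator $f\mapsto d\beta(f\alpha)$ has a non-null symbol and $KR$ is dense in $\cO$. So this ideal is not null, and it is equal to $L$. Since $\{u,fv\}=f\{u,v\}+X_u(f)v$, we have $\beta(JG_0)\subset J\cL$. Hence, every element of $L$ has a Hamiltonian function in $J\cL$, and
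\[
\cL=\{\cL,\cL\}\subset\{\cL,J\cL\}\subset J\cL.
\]
By Lemma \ref{rank}, $\cL$ lies in the $R$-module generated by the functions $g^{-2}\omega(Y_i,Y_j)$. Proposition \ref{pair}, with $G=\cL$, shows that $R$ is $L$-simple and that $(R,\Theta)$ is a simple pair.

Put $\Lambda=R\cL=\omega(\Theta,\Theta)$. It is a finitely generated $R$-submodule of $\cO$, on which $\Theta$ acts by a flat connection. We claim that it has rank one.

The forms $\eta=\varphi\circ\omega$, with $\varphi\in\Lambda^*$, make up an $L$-stable submodule $B\cong\Lambda^*$ of $\wedge^2\Theta^*\subset\wedge^2\Omega$. Since $L$ preserves $\omega$, it acts on $B$ through the dual connection. Thus, from (\ref{dual}), the Lie derivatives satisfy
\[
Y\eta=\sum_a g_a\,Y(f_a)\,Y_a\eta
\]
for all $Y\in L$, and then for all $Y\in KL$. The right-hand side vanishes at the origin whenever $Y$ does. Therefore $\fg_0$ annihilates $B(0)$, so $B(0)\subset K\omega$ and, by Lemma \ref{fiber}, $B\subset\cO\omega$. As $\wedge^2\Theta^*\otimes_R\cO=\wedge^2\Omega$, the claim follows.

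We now use Lemma \ref{tors} three times. The module $\Lambda$ is invertible. The map $\Theta\to\Theta^*\otimes\Lambda$ induced by $\omega$ is an isomorphism. The submodule $G_0$ of $\Theta^*\otimes\Lambda^2$, having rank $n$, is the whole module. In particular, $v\,du\in G_0$ for all $u,v\in\Lambda$, and so $\{\Lambda,\Lambda\}\subset\beta(G_0)\subset\cL$. We conclude that $L$ is the span of the fields $[X_u,X_v]$ with $u,v\in\Lambda$.

\subsection{The contact series}

Let $\fs=K_n$, with $n=2m+1$. The algebra $\fg_0$ contains $\mathfrak{sp}_{2m}$ and the fields $t\partial_{p_i}$, $t\partial_{q_i}$. So, by Lemma \ref{fiber}, a non-null $L$-stable subspace $B\subset A^j$ generates one of the $\cO$-modules $\theta^{j-e}S^e\Omega$, with $0\leq e\leq j$. We write $e=e(B)$.

\begin{lemma}\label{Q}
If $\theta\alpha\in A^2$, with $\alpha\in\Omega$, there is a differential operator $Q$ of order at most one such that $Q\cL\subset\cL$ and whose first order part is a non-null rational multiple of $\pi(\alpha)$. If $a\theta^2\in A^2$, then $a\in R(\cL)$.
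\end{lemma}
\begin{pf}
Let $\theta\alpha$ be the symbol of $\rho=\sum u_i\otimes v_i$. We may suppose that $\rho$ is symmetric. Put $U_i=X_{u_i}$ and $U_i'=X_{v_i}$. We have $\dv X_u=(m+1)\partial_tu$ and
\[
\{u,\cdot\}=X_u+\lambda\dv X_u,\qquad\lambda=-1/(m+1).
\]
From (\ref{rel}) and (\ref{hess}), we obtain $\sum U_i\otimes U_i'=0$ in $W\otimes_\cO W$ and
\begin{align*}
Y&=\sum(\dv U_i)\,U_i'=-(m+1)\,\pi(\alpha),\\
g&=\sum(\dv U_i)(\dv U_i')=-2(m+1)^2\,\alpha(\partial_t).
\end{align*}
Differentiating the relation $\sum U_i\otimes U_i'=0$, we get $\sum U_i\circ U_i'=-Y$. By symmetry, $\sum(\dv U_i')U_i=Y$, and so $\sum U_i(\dv U_i')=\dv Y-g$. Therefore,
\[
Q=\sum\{u_i,\{v_i,\cdot\}\}=(2\lambda-1)\,Y+\lambda\dv Y+\lambda(\lambda-1)\,g.
\]
Since $\lambda<0$, both assertions follow.
\end{pf}

\begin{lemma}\label{cube}
There is a non-null $a\in\cO$ such that $a\theta^3\in A^3$.
\end{lemma}
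\begin{pf}
Put $e=e(A^6)$. If $e\geq2$ then $e(A^2)=2$, and (\ref{hess}) shows that $N(0)=S^2C(0)$. We distinguish two cases.

$(i)$ Suppose that $e\leq3$. Take $B=\partial_NA^6$ if $e\geq2$, and $B=\partial_L\partial_LA^6$ if $e\leq1$. Then $B$ is a non-null $L$-stable subspace of $A^4$ with $e(B)\leq1$. If $e(B)=0$, it is sufficient to differentiate once more.

If $e(B)=1$, choose $\theta^3\alpha\in B$ with $\pi(\alpha)\neq0$ and $X\in L$ with $\theta(X)\neq0$. Then
\[
\partial_X^2(\theta^3\alpha)=6\,\theta(X)^2\,\theta\alpha+6\,\theta(X)\,\alpha(X)\,\theta^2\in A^2.
\]
Lemma \ref{Q} gives an operator $Q$ preserving $\cL$ whose first order part is a non-null field $Y\in C$. Since $B$ generates $\theta^3\Omega$, there is a tensor $\rho$ with symbol $\theta^3\alpha'\in B$ and $\alpha'(Y)\neq0$. The symbol of $(Q\otimes1)\rho$ is $\alpha'(Y)\theta^3$.

$(ii)$ Suppose that $e\geq4$. Then $e(A^5)\geq4$ and $e(A^4)=4$. By Lemma \ref{HK}, $R_0=R(N)$ contains a non-constant function. Let $F$ be its field of fractions, so that $\dim_FFL=n$ by Lemma \ref{rank}.

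The fields $M(df)$, with $M\in N$ and $f\in R_0$, belong to $FL$ and generate $C$ over $\cO$. Hence $FL\cap C$ has dimension $n-1$, and $\cL=\theta(L)\subset Fu_0$ for any non-null $u_0\in\cL$.

The space $G_0=\partial_NA^5\subset A^3$ is a non-null $L$-stable $R_0$-module, so $\theta^3$ lies in its $\cO$-span. In the frame $Y_1,\dots,Y_n$ of Lemma \ref{rank}, the coefficients of the elements of $A^3$ belong to $A^0=\cL\cL\subset Fu_0^2$. The coefficients of $\theta^3/u_0$ also belong to $Fu_0^2$. A linear system with coefficients in $F$ which is solvable in an extension is solvable in $F$. Thus $\theta^3/u_0\in FG_0$, and we clear denominators.
\end{pf}

For $u\in\cL$ we have $\partial_{X_u}(a\theta^3)=3au\,\theta^2\in A^2$. By Lemma \ref{Q}, $a\cL\subset R(\cL)$. So $R=R(\cL)$ contains a non-constant function.

If $J$ is a non-null $L$-stable ideal of $R$, then $J\cL$ is a non-null ideal of $\cL\cong L$, that is, $J\cL=\cL$. Moreover, $\cL\subset\sum Rg^{-1}\theta(Y_i)$ by Lemma \ref{rank}. From Proposition \ref{pair}, $R$ is $L$-simple and $(R,\Theta)$ is a simple pair, with $\Theta=RL$.

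The map $\theta:\Theta\to\Lambda=\cL$ is $R$-linear and surjective. Its kernel $C_R$ contains the fields $X_{fu}-fX_u=u\,\pi(df)$, for $f\in R$ and $u\in\cL$. Hence $C_R$ generates $C$ over $\cO$ and has rank $n-1$. By Lemma \ref{tors}, $\Lambda$ is invertible and the map $C_R\to C_R^*\otimes\Lambda$ is an isomorphism.

The elements of $L$ preserve $C_R$. Conversely, if $Y\in\Theta$ preserves $C_R$, then it preserves $C$, and $Y=X_{\theta(Y)}\in L$. This ends the proof of Theorem \ref{four}.\hfill$\Box$

\section{The classification theorem}

The simplicity of the algebras of Cartan type is studied in \cite{Jo,Sk}. For completeness, we prove the statement which we need.

\begin{proposition}\label{simple}
A Lie algebra $L$ of Cartan type over a simple pair $(R,\Theta)$ is infinite-dimensional and simple, and $RL=\Theta$.
\end{proposition}
\begin{pf}
Let $F$ be the field of fractions of $R$. Since $\Theta$ acts faithfully, the $k$-space $dR$ spans $(F\Theta)^*$, and so it is Zariski dense there. By Lemma \ref{tors}, $R\,dR=\Theta^*$.

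In types $S$ and $K$, the elements $\delta(fP)-f\delta(P)$ and $X_{fu}-fX_u$ show that $RL=\Theta$. In type $H$ they show that the $X_u$ generate $\Theta$. In this last case $RL$ is stable under the $X_u$, and it contains the values of the symbols of the operators $f\mapsto[X_u,X_{fv}]$. So it has rank $n$, and again $RL=\Theta$. Thus, in all cases, $R$ is $L$-simple.

In each type there is a differential operator $D:R\to L$ with non-null symbol. For a suitable $f$, transcendental over $k$, we have $D(f^j)=f^jq(j)$, where $q$ is a non-null polynomial with coefficients in $F\Theta$. These elements span an infinite-dimensional space over $k$.

If $b$ is a bidifferential operator of total order at most $r$ along $\Theta$, with symbol $\sigma_b$ in degree $r$, then
\begin{equation}\label{diff}
\sum_{i=0}^r(-1)^i\binom ri\,b(gf^{r-i},f^i)=r!\,g\,\sigma_b(df,-df),\qquad f,g\in R.
\end{equation}
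Let $I$ be an ideal of $L$ and $0\neq X\in I$. In each case we consider an $L$-stable $k$-subspace $G$ of a finitely generated module, and we show that $G$ contains an $R$-submodule of full rank. The largest $R$-submodule of $G$ is $L$-stable, so Lemma \ref{tors} will imply that $G$ is the whole module.

$(W)$ Take $G=I$ and $b(f,g)=[fY,[X,gY]]$, with $Y\in\Theta$. By (\ref{diff}), $G$ contains $R\,X(f)Y(f)Y$ for all $f$ and $Y$. Hence $I=\Theta$.

$(S)$ Take $G=\delta^{-1}(I)$ and $b(f,g)=[X,\delta(fP)]\wedge\delta(gP')$. By (\ref{diff}), $G$ contains $R\,X(f)\,P(df)\wedge P'(df)$ for all $f$, $P$ and $P'$. Since $n\geq3$, these submodules add up to one of full rank. Hence $I=\delta(\wedge^2\Theta)$.

$(H,K)$ After choosing a basis of $F\otimes\Lambda$, the bracket takes the form $\{u,v\}=\pi(du,dv)+uZ(v)-vZ(u)$, for a bivector $\pi$ and a field $Z$. If $\rho=\sum u_i\otimes v_i\in\Lambda\otimes_k\Lambda$ satisfies $\sum u_iv_i=0$, then $\alpha=\sum v_i\,du_i$ is a well-defined element of $\Theta^*\otimes\Lambda^2$, and
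\begin{equation}\label{beta}
\sum\{u_i,v_i\}=-\langle\pi,d\alpha\rangle-2\alpha(Z)
\end{equation}
depends only on $\alpha$. Let $G$ be the set of those $\alpha$ for which $\sum[X_{u_i},X_{v_i}]\in I$.

For $Y\in L$, let $D_X,D_Y$ be the first order operators by which $X,Y$ act on $\Lambda$, and take
\[
\rho=\sum_{i=0}^4(-1)^i\binom4i\,D_XD_Y(gf^{4-i}u)\otimes D_Y(f^iv).
\]
By (\ref{diff}), $G$ contains $R\,X(f)Y(f)^2\,uv\,df$. Hence $G=\Theta^*\otimes\Lambda^2$. In type $H$, the tensor $u\otimes v-v\otimes u$ gives $[X_u,X_v]\in I$. In type $K$, the right-hand side of (\ref{beta}) is $-(m+2)u$ for $\alpha=u\theta$, which gives $X_u\in I$.
\end{pf}

We can now state our main result.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item[$(i)$] Every infinite-dimensional simple Lie algebra over $k$ with a proper subalgebra of finite codimension is isomorphic to a Lie algebra of Cartan type over a simple pair.
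\item[$(ii)$] The same holds for every simple Lie algebra $L$, infinite-dimensional over its centroid $\Gamma$, such that $L\otimes_\Gamma K$ has a proper subalgebra of finite codimension for some field $K\supset\Gamma$.
\item[$(iii)$] If $k$ is algebraically closed, the algebras in $(i)$ are exactly the Lie algebras of Cartan type over the simple pairs $(R,\Theta)$ for which there is a homomorphism of $k$-algebras $R\to k$.
\end{enumerate}
\end{theorem}
\begin{pf}
In $(ii)$ we may suppose that $K$ is algebraically closed. Then $(i)$ and $(ii)$ follow from Lemma \ref{red} and Theorem \ref{four}.

If $k$ is algebraically closed and $L$ is as in $(i)$, then $\Gamma=k$ and we can take $K=k$. Evaluation at the origin gives a homomorphism $R\to k$. Conversely, let $\mathfrak m$ be the kernel of such a homomorphism and let $L$ be of Cartan type over $(R,\Theta)$. By Proposition \ref{simple}, $L$ is infinite-dimensional and simple, and the subalgebra $L\cap\mathfrak m\Theta$ has codimension $n$.
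\end{pf}

\begin{corollary}
Every infinite-dimensional simple Lie algebra of smooth vector fields on a manifold, of regular vector fields on an algebraic variety, or of formal vector fields in finitely many variables is of Cartan type over a simple pair.
\end{corollary}
\begin{pf}
In the first two cases, take the fields which vanish at a point where some field of the algebra does not. In the last one, take the first term of the filtration by the order of vanishing which is a proper subspace. These are proper subalgebras of finite codimension.
\end{pf}

Razmyslov \cite{R2} proved that a non-null finitely generated Lie algebra over an algebraically closed field of characteristic zero, satisfying all the identities of some $W_n$, has a proper subalgebra of finite codimension. Using this result and Theorem \ref{main}, we obtain

\begin{corollary}
Over an algebraically closed field of characteristic zero, a finitely generated simple Lie algebra which satisfies all the identities of some $W_n$ is either finite-dimensional or of Cartan type over a simple pair.
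\end{corollary}

\begin{remark}{\rm
We have not considered when two sets of data define isomorphic Lie algebras. Nor do we decide whether, in the last corollary, the identities of $W_n$ can be replaced by a single standard identity of arbitrary degree. For degree five, see \cite{R1}.}
\end{remark}

\section{Two examples}

The following examples explain why Theorem \ref{main} is stated with divergences instead of volume forms, and with simple pairs instead of the full algebra of derivations of a ring.

\begin{example}{\rm
Let $R=k[x_1,\dots,x_n]$, with $n\geq3$, let $\Theta=\Der_kR$ and let $\varphi$ be a non-constant polynomial. The map $X\mapsto\dv X+X(\varphi)$ is a divergence. The corresponding algebra $L$ of type $S$ is a simple Lie algebra of polynomial vector fields.

If $L$ preserved a volume form $f\,dx_1\wedge\dots\wedge dx_n$, with $f$ a non-null rational function, then $RL=\Theta$ would give $df=f\,d\varphi$, which is impossible. Thus the completion of $L$ preserves a volume form, but $L$ preserves no rational one. The obstruction is the class of $d\varphi$ modulo logarithmic differentials, an algebraic counterpart of the modular class of \cite{ELW}.}
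\end{example}

\begin{example}{\rm
Let $A\subset k^n$ be an additive subgroup which spans $k^n$, and let $R$ be its group algebra, with basis $e^a$, $a\in A$. Let $\Theta$ be the free module generated by the derivations $\partial_i(e^a)=a_ie^a$. A $\Theta$-stable ideal is spanned by some of the units $e^a$, so $(R,\Theta)$ is a simple pair of rank $n$. The augmentation is a homomorphism $R\to k$.

For $k$ algebraically closed, the algebras of Cartan type over these pairs all occur in Theorem \ref{main} $(iii)$. The transcendence degree of $R$ is the rank of the group $A$, which may be larger than $n$ and even infinite.}
\end{example}

\end{document}
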